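\documentclass{amsart}
\usepackage{amssymb}
\usepackage[noadjust]{cite}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{problemM}{Problem M}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\PSL}{PSL}

\begin{document}

\title{Mahler's implicit equations and the modular invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1969, Mahler drew attention to the functional equations $P(q,f(q),f(q^\ell))=0$, where $P$ is an arbitrary polynomial. We determine all Puiseux series that satisfy such an equation together with an algebraic differential equation. They are exactly the series that are algebraic over $\C(q,j)$, where $j$ is the modular invariant. Nothing is assumed about the degree of $P$ or about its dependence on $q$.
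\end{abstract}

\maketitle

\section{Introduction}

In 1896, Moore proved that the series $f(q)=\sum q^{2^n}$, which satisfies $f(q^2)=f(q)-q$, is hypertranscendental: it satisfies no algebraic differential equation~\cite{moore}. Mahler extended this result while developing his method in transcendence theory~\cite{mahler30}. Work on linear equations involving the substitution $q\mapsto q^\ell$~\cite{keiji,bezivin,dhr,ss} culminated in the theorem of Adamczewski, Dreyfus and Hardouin that a Laurent series solution of a linear Mahler equation over $\C(q)$ is rational or hypertranscendental~\cite{adh}.

Here we settle the corresponding question for all nonlinear equations of first order, $P(q,f(q),f(q^\ell))=0$. Mahler proposed the study of these implicit equations in~\cite{mahler69}, and the values of their solutions were investigated by Nishioka~\cite{kumiko}. The linear dichotomy fails for them, because the modular invariant $j$ satisfies both a modular equation and a differential equation. We show that $j$ accounts for every transcendental exception. The closest earlier theorem that we know is that of Becker and Bergweiler on conjugacies in complex dynamics~\cite{bb}, which covers $f(q^\ell)=R(f(q))$ for a rational function $R$ with constant coefficients. Algebraic independence of solutions of polynomial Mahler equations is studied in~\cite{mns}.

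To state the problem, let $\cP=\bigcup_{N\ge1}\C((q^{1/N}))$ be the field of formal Puiseux series. It is algebraically closed. We write $\overline E$ for the algebraic closure in $\cP$ of a subfield $E$, and we put $k=\overline{\C(q)}$. Fix an integer $\ell\ge2$, and let
\[
(\sigma h)(q)=h(q^\ell),\qquad \delta=q\frac{d}{dq},\qquad\text{so that}\qquad \delta\sigma=\ell\,\sigma\delta .
\]
A series $f$ is \emph{differentially algebraic} if $k(f,\delta f,\delta^2f,\dots)$ has finite transcendence degree over $k$. That degree is the \emph{differential order} of $f$.

\begin{problemM}
Find all differentially algebraic series $f\in\cP$ such that
\begin{equation}\label{eq:mahler}
P(q,f,\sigma f)=0
\end{equation}
for some nonzero polynomial $P\in\C[q,X,Y]$.
\end{problemM}

Section~\ref{sec:solutions} solves Problem M. Section~\ref{sec:properties} extracts two tests for hypertranscendence that can be applied directly to $P$, and gives an example.

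\section{Solutions}\label{sec:solutions}

The answer involves the modular invariant $j=q^{-1}+744+196884q+\cdots$. Recall that $j$ has differential order three~\cite{mahlerj}, and that $j$ and $\sigma j$ are related by the modular polynomial of level $\ell$, which is symmetric and irreducible over $\C$.

\begin{theorem}\label{thm:main}
The solutions of Problem M are exactly the elements of $\overline{\C(q,j)}$. In particular, every Puiseux series satisfying~\eqref{eq:mahler} is either algebraic over $\C(q,j)$ or hypertranscendental.
\end{theorem}

\begin{remark}
The statement does not extend to Mahler equations of higher order, which we do not classify. The series $\theta=\sum_{n\in\Z}q^{n^2}$ is differentially algebraic and satisfies
\[
\theta(q)^2+\big(2\theta(q^4)-\theta(q)\big)^2=2\theta(q^2)^2 .
\]
It is transcendental over $\C(q,j)$, since $\theta^4/\delta j$ is a modular function.
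\end{remark}

Write $q=e^{2\pi i\tau}$. For $z\in\cP\setminus\C$, the Schwarzian derivative of $\tau$ with respect to $z$ is
\begin{equation}\label{eq:S}
S(z)=\{\tau;z\}=-\frac{\delta^3z}{(\delta z)^3}+\frac32\,\frac{(\delta^2z)^2}{(\delta z)^4}.
\end{equation}
The main step in the proof is the next theorem. It says that one algebraic change of unknown removes $q$ from the Mahler equation and from the differential equation at the same time.

\begin{theorem}\label{thm:descent}
Let $f\notin k$ solve Problem M. Then $f$ has differential order three, and there is a series $z$ with $\overline{k(z)}=\overline{k(f)}$ such that
\begin{equation}\label{eq:autonomous}
\sigma z\in\overline{\C(z)}\qquad\text{and}\qquad S(z)\in\overline{\C(z)}.
\end{equation}
\end{theorem}

The series $z$ is then identified by analytic continuation.

\begin{proposition}\label{prop:uniform}
If $z\in\cP\setminus\C$ satisfies~\eqref{eq:autonomous}, then $\overline{\C(z)}$ contains $q$ or $j$.
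\end{proposition}

\subsection{Proof of Theorem~\ref{thm:descent}}\label{sec:descent}

We use K\"ahler differentials over $\C$ and over $k$, and we regard $\Omega_{E/k}$ as a subset of $\Omega_{\cP/k}$ when $k\subset E\subset\cP$. Elements of $\cP$ are algebraically independent over $k$ exactly when their differentials are linearly independent. The same holds over $\C$.

The automorphism $\sigma$ acts on forms by $\sigma(g\,dh)=\sigma g\,d\sigma h$. An \emph{eigenform} is a nonzero form $\omega$, of any degree, with $\sigma\omega=c\,\omega$ for some $c\in\C^*$.

Suppose that $k\subset E=\sigma E$. We call a derivation $D$ of $E$ \emph{admissible} if $D=\delta$ on $k$ and $D\sigma=\ell\sigma D$. Its Lie derivative $\cL_D(g\,dh)=Dg\,dh+g\,dDh$ commutes with $d$, obeys the Leibniz rule for wedge products, and satisfies $\cL_D\sigma=\ell\sigma\cL_D$.

\begin{lemma}\label{lem:eigen}
\textup{(a)} If $h\in\cP$ and $\sigma h-ch\in\C$ for some $c\in\C^*$, then $h\in\C$.

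\textup{(b)} Let $\omega=\sum h_i\omega_i$, where $\omega$ and the $\omega_i$ are eigenforms and the $\omega_i$ are linearly independent over $\cP$. Then every $h_i$ lies in $\C$, and $h_i=0$ unless $\omega_i$ has the same eigenvalue as $\omega$.
\end{lemma}

\begin{proof}
In (a), we may remove the constant term of $h$, and then $\sigma h=ch$. If $h\ne0$, its lowest exponent $r\ne0$ would satisfy $\ell r=r$. In (b), the eigenvalues $c$ and $c_i$ satisfy $c_i\sigma h_i=ch_i$, so (a) applies.
\end{proof}

\begin{lemma}\label{lem:closed}
Every closed eigenform in $\Omega_{\cP/\C}$ is a constant multiple of $dq/q$.
\end{lemma}

\begin{proof}
Each form is defined on a smooth complex variety $U$ whose function field is a subfield of $\cP$. Let $\overline U$ be a smooth projective compactification with normal crossing boundary. Call a $1$-form \emph{logarithmic} or \emph{holomorphic} if it is so on some such $\overline U$.

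First let $\lambda$ be a logarithmic eigenform, with eigenvalue $c$. By means of the quasi-Albanese map~\cite{iitaka}, we can write $\lambda=a^*\nu$, where $A$ is a complex semi-abelian variety, $a\in A(\cP)$, and $\nu$ is an invariant form. For a $\cP$-point $b$ of a semi-abelian variety, let $\langle b\rangle$ be the connected algebraic group generated by differences of points in the Zariski closure of $b$. An invariant form pulls back to zero under $b$ if and only if it vanishes on $\langle b\rangle$.

Choose $\dim A$ minimal. Then $\langle a\rangle=A$, and $\nu$ vanishes on no algebraic subgroup of positive dimension. The group $B=\langle(a,\sigma a)\rangle\subset A\times A$ projects onto both factors, and $\mathrm{pr}_2^*\nu-c\,\mathrm{pr}_1^*\nu$ vanishes on $B$. So $\nu$ vanishes on the kernels of both projections $B\to A$, which are therefore isogenies. It follows that the space $V$ of pullbacks under $a$ of invariant forms satisfies $\sigma V=V$.

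Since $(\sigma\beta)(\delta)=\ell\sigma(\beta(\delta))$, the values $\beta(\delta)$ for $\beta\in V$ form a finite-dimensional $\sigma$-stable subspace of $\cP$. By Lemma~\ref{lem:eigen}(a), $\sigma$ has no eigenvector in $\cP/\C$, so all these values are constants.

Let $a'$ be the image of $a$ in the abelian quotient of $A$. By properness, $a'$ is defined over some $\C[[q^{1/N}]]$. Hence $\beta(\delta)$ has zero constant term, and so vanishes, whenever $\beta$ comes from this quotient. Thus $a'$ is a complex point, and after a translation $a$ lies in a torus. Its coordinates $u_i$ satisfy $\delta u_i/u_i\in\C$, so they are monomials in $q$. This proves $\lambda\in\C\,dq/q$.

Now let $\alpha$ be any closed eigenform. The space $H^1(U,\C)$ is the direct sum of the logarithmic forms and the conjugates of the holomorphic forms, compatibly with pullbacks~\cite[Section 3.2]{deligne}. So $[\alpha]=[\lambda]+\overline{[\mu]}$ with $\lambda$ logarithmic and $\mu$ holomorphic, and uniqueness gives $\sigma\lambda=c\lambda$ and $\sigma\mu=\bar c\mu$. Both are multiples of $dq/q$, which forces $\mu=0$. A closed algebraic $1$-form without periods is exact, so $\alpha-\lambda=dh$ with $h\in\cP$. Then $\sigma h-ch\in\C$, and $dh=0$ by Lemma~\ref{lem:eigen}(a).
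\end{proof}

\begin{lemma}\label{lem:flat}
If $D$ is an admissible derivation of $E$, then no closed eigenform $\omega\in\Omega_{E/k}$ satisfies $\cL_D\omega=0$.
\end{lemma}

\begin{proof}
Because $(dq/q)(D)=1$, every form over $k$ has a unique lift to a form over $\C$ that is killed by the contraction $\iota_D$. Suppose that $\cL_D\omega=0$, and let $\alpha$ be the lift of $\omega$. By uniqueness, $\alpha$ is an eigenform and $\cL_D\alpha=0$. Cartan's formula gives $\iota_Dd\alpha=0$, so $d\alpha$ is the lift of $d\omega=0$. Lemma~\ref{lem:closed} now gives $\alpha\in\C\,dq/q$, that is, $\omega=0$.
\end{proof}

The next proposition will produce the new unknown $z$. Step 3 of its proof is an argument of Hrushovski on first-order differential equations; see~\cite{fm}. Step 2 concerns a consistent system in the sense of Sch\"afke and Singer~\cite{ss}, here with algebraic coefficients.

\begin{proposition}\label{prop:integral}
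Let $K=\sigma K$ be an algebraically closed subfield of $\cP$ containing $k$, of transcendence degree one over $k$. If $D$ is an admissible derivation of $K$, then $Dz=0$ for some $z\in K\setminus\C$.
\end{proposition}

\begin{proof}
Assume that the constants of $D$ are just $\C$. The forms in $\Omega_{K/k}$ killed by $\cL_D$ then make up a $\sigma$-stable complex vector space of dimension at most one, and they are closed. By Lemma~\ref{lem:flat},
\begin{equation}\label{eq:noform}
\cL_D\omega\ne0\qquad\text{for every nonzero }\omega\in\Omega_{K/k}.
\end{equation}

A \emph{model} will mean a field $F$ with $k\subsetneq F\subset K$ that is finitely generated over $k$ and stable under $D$. For instance, $k(x,Dx)$ is a model for each $x\in K\setminus k$. At a place $v$ of $F/k$ with uniformizer $s$, the derivation $D$ acts on the completion $k((s))$ as $\delta$ on coefficients plus $(Ds)\,\partial/\partial s$. We call $v$ a \emph{pole} if $v(Ds)<0$, and \emph{invariant} if $v(Ds)>0$. There are finitely many poles. A model is \emph{regular} if it has none, that is, if $D$ preserves the valuation ring of every place.

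\medskip
\noindent\textbf{Step 1} (A regular model is rational and unique).
Let $F$ be regular. By a classical theorem on equations without movable singularities~\cite{matsuda,buium}, the smooth projective curve of $F$ is the base change to $k$ of a complex curve, and $D$ differs from the coefficientwise derivation by a global vector field. In positive genus, a holomorphic form on the complex curve would contradict~\eqref{eq:noform}. So $F=k(x)$, and $Dx$ is a polynomial in $x$ of degree at most two. There is at most one invariant place. Indeed, two could be moved to $x=0$ and $x=\infty$, giving $Dx/x\in k$ and $\cL_D(dx/x)=0$.

Let $F'$ be another regular model. Take a place of $FF'$ above a place of $F$ that is not invariant. If $s$ is a uniformizer of the latter, then $Ds$ is a unit of $k[[s]]$, and the completion of $FF'$ is $k((s^{1/e}))$ for some $e$. Let $h\in F'\cap k[[s^{1/e}]]$. If $h$ had a least non-integer exponent $r$, then $D^mh$ would contain the exponent $r-m$ for all $m$, contrary to the regularity of $F'$. Hence $F'\subset k((s))$ and $e=1$. Thus $FF'/k(x)$ ramifies over at most one place, so $F'\subset F$. By symmetry $F'=F$. In particular, $\sigma F=F$.

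\medskip
\noindent\textbf{Step 2} (There is no regular model).
Suppose that $F=k(x)$ is regular. The Riccati equation for $x$ is the projectivization of a system
\begin{equation}\label{eq:system}
\delta\mathbf y=A\mathbf y,\qquad A\in\mathfrak{sl}_2(k).
\end{equation}
Since $\sigma x$ is a M\"obius transform of $x$ over $k$, the matrices $A$ and $\ell\sigma A$ are gauge equivalent over $k$.

For $b\in\Q$, let $T_b$ be the automorphism $q^r\mapsto e^{2\pi ibr}q^r$ of $\cP$. It preserves $k$, commutes with $\delta$, and satisfies $\sigma T_b\sigma^{-1}=T_{b/\ell}$. Choose $u=q^{1/N}$ such that $A$ has entries in $\C((u))$. The gauge class of~\eqref{eq:system} is fixed by $\sigma$ and $T_N$, hence by every $T_{N/\ell^m}$. So $A(u)$ is equivalent over $k$ to $A(\zeta u)$, where $\zeta=e^{2\pi i/\ell^m}$. Let $\Sigma\subset\C^*$ be the finite set of branch points and poles of the algebraic function $A(u)$. Choose $m$ so that $\Sigma$ and $\zeta^{-1}\Sigma$ are disjoint.

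All singularities of~\eqref{eq:system} are regular. An irregular one above $\C^*$ would lie above both $\Sigma$ and $\zeta^{-1}\Sigma$. As for $0$ and $\infty$, let $\rho$ be the largest slope of the system~\cite[Chapter 3]{vdps} at the valuations of $k$ with $v(q)=\pm1$. It is finite and depends only on the gauge class. Replacing $A$ by $\ell\sigma A$ multiplies it by $\ell$, so $\rho=0$.

Let $M$ be the field of germs, at a general point, generated over $\C(u)$ by all branches of $A(u)$ and all solutions of the corresponding systems. It is a Picard--Vessiot extension of $\C(u)$ with regular singularities. Define $M'$ in the same way from $A(\zeta u)$. Then $MM'$ is finite over $M'$. In the fundamental group of $\C^*\setminus(\Sigma\cup\zeta^{-1}\Sigma)$, the normal subgroup generated by the loops around $\Sigma$ fixes $M'$, so it acts on $M$ through a finite group. The loops around $\zeta^{-1}\Sigma$ fix $M$. As $\pi_1(\C^*)=\Z$, the monodromy group of $M$ has a cyclic subgroup of finite index.

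The monodromy of a regular singular system is Zariski dense in its differential Galois group~\cite[Theorem 5.8]{vdps}. The Galois group of~\eqref{eq:system} over $k$ is therefore a connected commutative subgroup of $\mathrm{SL}_2(\C)$, so it is diagonalizable or unipotent. After a M\"obius change of $x$, we have $Dx/x\in k$ or $Dx\in k$. Then $dx/x$ or $dx$ contradicts~\eqref{eq:noform}.

\medskip
\noindent\textbf{Step 3} (Some model is stable under $\sigma$).
Let $G$ be the group of $k$-automorphisms of $K$ that commute with $D$. Let $F$ be a model, with smooth projective curve $C$ over $k$. We claim that $G$ has only finitely many restrictions to $F$.

If not, their graphs give infinitely many $D$-invariant curves in $C\times C$. The Darboux--Jouanolou theorem states that a rational vector field on an irreducible complex variety with infinitely many invariant irreducible hypersurfaces has a nonconstant rational first integral~\cite{fm,bmt}. We apply it to $C\times C$, viewed as a complex threefold by defining it over a finite extension of $\C(q)$. This gives $h\in k(C\times C)\setminus\C$ with $Dh=0$.

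Embed the function field of the second factor in a universal differential field $\cU$ over $k$. Then $h\in\cU(C)$, and $h\notin\cU$ because $F$ has only complex constants. Let $R\ne\cU$ be the subfield of $\cU(C)$ generated by $\cU$ and the constants of $\cU(C)$. These constants are linearly disjoint from $\cU$ over the constants of $\cU$. So $R=\cU(C')$ for a smooth projective curve $C'$ defined over the constants, and $D$ acts coefficientwise on it. In particular, $D$ has no pole on $C'$.

The field $R$ is stable under all differential automorphisms of $\cU/k$, whose fixed field is $k$. Hence the curve $C\times_{C'}C$, which determines $R$, is defined over $k$. So $R=\cU F_1$ with $F_1=R\cap F$. Then $F_1$ is a regular model, contradicting Step 2. This proves the claim.

Let $F_0$ be the fixed field of $G$. It lies in $F$, because $G$ contains $\operatorname{Gal}(K/F)$. It is larger than $k$, because it contains the symmetric functions of each $G$-orbit that meets $F$. So $F_0$ is a model. Since $\sigma$ normalizes $G$, we have $\sigma F_0=F_0$.

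\medskip
\noindent\textbf{Step 4} (The contradiction).
By Step 2, $F_0$ has a pole $v$. The poles are permuted by $\sigma$, so some power $\sigma^m$ fixes $v$ and acts on the completion $k((s))$. Put $p=-v(Ds)\ge1$. Comparing leading terms shows that $D$ maps $sk[[s]]$ bijectively onto $s^{-p}k[[s]]$, lowering valuations by $p+1$. So there is a unique $w\in sk[[s]]$ with $Dw=1$, and uniqueness gives $\sigma^mw=\ell^mw$. Then $t=w^{1/(p+1)}$ is a uniformizer with $\sigma^mt=\lambda t$ for some $\lambda\in\C^*$.

Among the elements of $F_0\setminus k$ that are finite at all places except $v$, let $r$ be the least order of the pole at $v$. Exactly one of them has the form $g=t^{-r}+\cdots$ with no constant term. The element $\lambda^r\sigma^mg$ has the same properties, so $\sigma^mg=\lambda^{-r}g$. This contradicts Lemma~\ref{lem:eigen}(a), applied with $\ell^m$ in place of $\ell$.
\end{proof}

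We can now prove Theorem~\ref{thm:descent}. The forms used below are modeled on Godbillon--Vey sequences; Casale~\cite{casale} used related geometric structures to study rational maps. From here on, differentials are taken over $k$, and $\cL=\cL_\delta$.

Let $f\notin k$ solve Problem M, with differential order $n$. Put
\[
K=\overline{k(f)},\qquad L=\overline{k(f,\delta f,\delta^2f,\dots)}.
\]
Equation~\eqref{eq:mahler} gives $\sigma K=K$ and $\sigma L=L$. If $n=1$, then $\delta$ is an admissible derivation of $K$ with only complex constants, which Proposition~\ref{prop:integral} forbids. So $n\ge2$.

There is an $a\in K^*$ with
\begin{equation}\label{eq:a}
\sigma(df)=a\,df,\qquad a=c\,q^r u,
\end{equation}
where $c\in\C^*$, $r\in\Q$, and $u$ has leading term $1$. The product $y=q^{r/(\ell-1)}\prod_{i\ge0}(\sigma^iu)^{-1}$ converges in $\cP$ and satisfies $\sigma y=(a/c)y$. Define
\[
\omega_i=\cL^i\Big(\frac{df}{y}\Big),\qquad\text{so that}\qquad\sigma\omega_i=c\,\ell^{-i}\omega_i .
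\]
The forms $\omega_0,\dots,\omega_{n-1}$ are a basis of the $\cP$-span $V$ of $\Omega_{L/k}$. As $\omega_n\in V$, Lemma~\ref{lem:eigen}(b) yields
\[
\omega_n=0.
\]
Expanding this gives $d\delta^nf=n(\delta y/y)\,d\delta^{n-1}f+\cdots$, where the omitted terms involve lower derivatives. Hence $\delta y/y\in L$, and $\cL(dy/y)\in V$.

Since $\cL(h\omega_0)=\delta h\,\omega_0+h\omega_1$, there is a unique $\eta\in dy/y+\cP\omega_0$ for which $\cL\eta\in V$ has no $\omega_1$-component. It lies in $\Omega_{L(y)/k}$, and
\begin{equation}\label{eq:structure}
d\omega_0=\omega_0\wedge\eta.
\end{equation}
Because $da\in\cP\omega_0$, the form $\sigma\eta$ has the same defining properties. So $\sigma\eta=\eta$, and $\sigma\cL\eta=\ell^{-1}\cL\eta$. By Lemma~\ref{lem:eigen}(b), either $\cL\eta=0$, or
\begin{equation}\label{eq:kappa}
\cL\eta=\kappa\,\omega_m,\qquad \kappa\in\C^*,\quad 0\le m<n,\quad m\ne1,\quad c=\ell^{m-1}.
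\end{equation}

\medskip
\noindent\textbf{Case 1} ($\cL\eta=0$).
We show that this cannot happen. Applying $\cL^i$ to~\eqref{eq:structure} gives $d\omega_i=\omega_i\wedge\eta$, and then $\omega_i\wedge d\eta=0$ for all $i$. If $n\ge3$, this forces $d\eta=0$.

Suppose that $n=2$ and $d\eta\ne0$. Then $d\eta=\lambda\,\omega_0\wedge\omega_1$, where $\lambda\in\C^*$ and $c^2=\ell$ by Lemma~\ref{lem:eigen}(b). Applying $d$ gives $-2\lambda\,\omega_0\wedge\omega_1\wedge\eta=0$, so $\eta\in V$. But neither $\omega_0$ nor $\omega_1$ has eigenvalue $1$, so $\eta=0$, a contradiction.

Thus $\eta$ is closed for every $n\ge2$, and Lemma~\ref{lem:flat} gives $\eta=0$. Now $\omega_{n-1}$ is a closed eigenform killed by $\cL$, contradicting the same lemma.

\medskip
\noindent\textbf{Case 2} (Equation~\eqref{eq:kappa} holds).
Applying $\cL^n$ to~\eqref{eq:structure} gives
\[
0=\sum_{i=1}^{n-m}\binom ni\,\omega_{n-i}\wedge\omega_{m+i-1}.
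\]
If $m\le n-2$, the coefficient of $\omega_{n-1}\wedge\omega_m$ is $n-\binom nm$, which is nonzero because $m\ne1$. So $m=n-1$, $n\ge3$, and $c=\ell^{n-2}$. Applying $\cL^{n-1}$ to~\eqref{eq:structure} now gives
\begin{equation}\label{eq:top}
d\omega_{n-1}=\omega_{n-1}\wedge\eta+(n-1)\kappa\,\omega_{n-2}\wedge\omega_{n-1}.
\end{equation}

The space $\Omega_{L(y)/k}$ has a basis of eigenforms, consisting of the $\omega_i$ together with $\eta$ if $\eta\notin V$. The form $d\eta$ is fixed by $\sigma$, and $\omega_0\wedge d\eta=0$ by~\eqref{eq:structure}. A basis form can have eigenvalue $1/c=\ell^{2-n}$ only if $n=3$ and the form is $\omega_2$. Lemma~\ref{lem:eigen}(b) therefore gives
\[
d\eta=\lambda\,\omega_0\wedge\omega_{n-1},\qquad\lambda\in\C,\qquad\lambda=0\text{ unless }n=3.
\]
Applying $\cL$, we get $\kappa\,d\omega_{n-1}=\lambda\,\omega_1\wedge\omega_{n-1}$. Comparison with~\eqref{eq:top} shows that $\eta\in V$. So $\eta$ is a constant multiple of $\omega_{n-2}$, and the constant is $\kappa$ by~\eqref{eq:kappa}. Equation~\eqref{eq:top} becomes
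\[
d\omega_{n-1}=(n-2)\kappa\,\omega_{n-2}\wedge\omega_{n-1}\ne0.
\]
Hence $\lambda\ne0$, and
\begin{equation}\label{eq:three}
n=3,\qquad c=\ell.
\end{equation}
Moreover $dy\in V$, so $y\in L$. After replacing $y$ by $y/\kappa$, we have $d\omega_0=\omega_0\wedge\omega_1$.

\medskip
It remains to construct $z$. Let $\xi$ be the $k$-derivation of $L$ with $\omega_0(\xi)=1$ and $\omega_1(\xi)=\omega_2(\xi)=0$, and put
\[
D=\delta-\xi .
\]
From $\sigma\omega_i=\ell^{1-i}\omega_i$ we get $\xi\sigma=\ell\sigma\xi$, so $D$ is admissible. It commutes with $\delta$, because $\omega_i([\delta,\xi])=-\omega_{i+1}(\xi)=0$ for $i=0,1,2$. Cartan's formula gives $\cL_\xi\omega_0=\omega_1$, so $\cL_D\omega_0=0$. This says that $d(Df)$ is a multiple of $df$. Hence $DK\subset K$.

Proposition~\ref{prop:integral} provides $z\in K\setminus\C$ with $Dz=0$. Since $D=\delta$ on $k$, we have $z\notin k$ and $K=\overline{k(z)}$. The constants of $D$ in $K$ form an algebraically closed $\sigma$-stable field that does not contain $q$. That field must be $\overline{\C(z)}$, and so $\sigma z\in\overline{\C(z)}$.

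Finally, write $z_i=\delta^iz$. The form $dz$ is a multiple of $\omega_0$, so $dz=(\xi z)\omega_0=z_1\omega_0$. Applying $\cL$ three times gives, modulo $\omega_0$,
\[
dz_1\equiv z_1\omega_1,\qquad dz_2\equiv2z_2\omega_1+z_1\omega_2,\qquad dz_3\equiv3z_3\omega_1+3z_2\omega_2+z_1\omega_3.
\]
Substituting in~\eqref{eq:S}, we find $dS(z)\equiv-\omega_3/z_1^2=0$. So $S(z)\in K$. Also $DS(z)=0$, because $D$ commutes with $\delta$. Hence $S(z)\in\overline{\C(z)}$, and Theorem~\ref{thm:descent} is proved.

\subsection{Proof of Proposition~\ref{prop:uniform}}

Put $E=\overline{\C(z)}$, so that $\sigma E=E$. By the chain rule for the Schwarzian, \eqref{eq:autonomous} holds for every nonconstant element of $E$. We may therefore change $z$ within $E$.

After subtracting a constant, inverting if necessary, rescaling, and taking a root, we may assume that $z=u+\cdots\in\C[[u]]$ with $u=q^{1/N}$. Then $\sigma z=\varphi(z)$ for an algebraic power series $\varphi(z)=z^\ell+\cdots$. The inverse series $u(z)$ is the normalized B\"ottcher coordinate of $\varphi$, so it converges~\cite[Theorem 9.1]{milnor}.

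Consequently each element of $E$ is a meromorphic function of $\tau$ on some half-plane $\operatorname{Im}\tau>R$. It has an integer period and a limit in $\mathbb P^1$ at $i\infty$. Any meromorphic function on such a half-plane that is algebraic over $\C(z)$ belongs to $E$. The field $E$ is stable under $\tau\mapsto\ell^{\pm1}\tau$ and $\tau\mapsto\tau+N$, hence under translation by the dense subgroup $N\Z[1/\ell]$ of $\R$.

Let $\HH$ be the upper half-plane. Put $W=\C$ if some nonconstant $h\in E$ is meromorphic on the union of $\HH$ and a disk centered on the real axis. Put $W=\HH$ otherwise. In the first case we may take the center $b$ in $N\Z[1/\ell]$, and we consider the functions $h(b+\ell^{-m}\tau)$. In the second case we consider $z(\ell^m\tau)$. Taking $m$ large, we obtain the following property.
\begin{itemize}
\item[($*$)] For each compact subset of $W$, some nonconstant element of $E$ is meromorphic on a domain containing that set and the half-plane $\operatorname{Im}\tau>1$.
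\end{itemize}

Let $\cX$ be the compact Riemann surface with function field $\C(z,S(z))$. For large $\operatorname{Im}\tau$, evaluation defines a holomorphic map $\tau\mapsto Z_0(\tau)\in\cX$. The local inverses of $Z_0$, and of its continuations, solve
\begin{equation}\label{eq:schwarz}
\{t;z\}=S(z)
\end{equation}
on $\cX$. Any two local solutions of~\eqref{eq:schwarz} differ by a M\"obius map. Let $\Sigma\subset\cX$ consist of the poles of $z$ and $S(z)$ and the zeros of $dz$. Near each point outside $\Sigma$, equation~\eqref{eq:schwarz} has an injective solution.

\begin{lemma}\label{lem:single}
Some nonconstant element of $E$ is meromorphic on all of $W$.
\end{lemma}

\begin{proof}
Exhaust $W$ by relatively compact convex domains $W_1\subset W_2\subset\cdots$ that meet the half-plane where $Z_0$ is defined. By ($*$), $Z_0$ is an algebraic function of a function meromorphic near $\overline{W_i}$. So $Z_0$ continues along all paths in $W_i$ that avoid a finite set $B_i$. This produces finitely many branches, any two of which are algebraically related, and each has a Puiseux expansion at the points of $B_i$.

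Choose a base point in $W_1\setminus\bigcup B_i$ at which $Z_0$ is defined. Let $\Phi_i$ be the finite set of branches obtained there by continuation in $W_i$. We show that $\Phi=\bigcup\Phi_i$ is finite.

Let $Z$ be a branch near $\tau_1\in B_i$, with limit $x\in\cX$ at $\tau_1$. Let $Z^+$ be its continuation once counterclockwise around $\tau_1$. If $x\notin\Sigma$, then $t\circ Z$ is a M\"obius map for an injective solution $t$ near $x$, so $Z^+=Z$.

If $x\in\Sigma$, the pair $(Z,Z^+)$ parametrizes part of an irreducible algebraic curve in $\cX\times\cX$. This curve depends only on $x$. To see this, let $\widetilde Z$ be a branch with the same limit at a point $\tau_2$. The inverses of $Z$ and $\widetilde Z$ solve~\eqref{eq:schwarz} in a sector at $x$. So, for suitable local determinations, $Z=\widetilde Z\circ\gamma$ for a M\"obius map $\gamma$ with $\gamma\tau_1=\tau_2$. Continuing around $\tau_1$ gives $Z^+=\widetilde Z^+\circ\gamma$. Changing the local determination does not change the curve, so the two curves agree. Call the curve $C_x$.

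Join two members of $\Phi$ by an edge if, in some order, they parametrize part of one of the finitely many curves $C_x$. Each vertex of this graph has finite degree, because both projections of $C_x$ are nonconstant. The graph is connected, because $\pi_1(W_i\setminus B_i)$ is generated by simple loops around single points, and such a loop fixes a branch or moves it to a neighbor. Continuation along any loop avoiding $\bigcup B_i$ is an automorphism of the graph, because it preserves algebraic relations.

Choose finitely many such loops that carry $Z_0$ to each of its neighbors. The orbit of $Z_0$ under the group they generate is closed under adjacency, so it is all of $\Phi$. These loops lie in a single $W_i$, and so $\Phi=\Phi_i$.

The elementary symmetric functions of the $z\circ Z$, for $Z\in\Phi$, are meromorphic on $W$ and algebraic over $\C(z)$. At least one of them is nonconstant.
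\end{proof}

We now take $z$ as in Lemma~\ref{lem:single} and redefine $\cX$ and $\Sigma$ accordingly. Then $S(z)$ is also meromorphic on $W$, and we have a holomorphic map $Z\colon W\to\cX$. Enlarge $N$ so that it is a period of $z$.
\begin{itemize}
\item[($**$)] If a holomorphic map from a round disk $\Delta\subset\mathbb P^1$ to $\cX$ agrees with $Z$ near a point of $\Delta\cap W$, then $\Delta\subset W$.
\end{itemize}
Indeed, $\Delta\cap W$ is connected, so otherwise $z$ would continue across a boundary point of $W$. For $W=\HH$, this contradicts the choice of $W$. For $W=\C$, it would make the periodic function $z$ rational.

Let $\Gamma$ be the group of automorphisms $\gamma$ of $W$ with $Z\circ\gamma=Z$. We draw two consequences from ($**$).

First, $Z(W)$ contains $\cX\setminus\Sigma$, and $Z$ is locally injective above that set. For let $U\subset\cX\setminus\Sigma$ be mapped injectively onto a round disk by a solution $t$ of~\eqref{eq:schwarz}. If $Z(\tau_1)\in U$, we can normalize $t$ so that $t\circ Z$ is the identity near $\tau_1$. Applying ($**$) to $t^{-1}$ gives $U\subset Z(W)$. So $Z(W)\setminus\Sigma$ is open and closed in $\cX\setminus\Sigma$.

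Second, the fibers of $Z$ above $\cX\setminus\Sigma$ are $\Gamma$-orbits. If $Z(\tau_1)=Z(\tau_2)\notin\Sigma$, then $Z\circ\gamma=Z$ near $\tau_1$ for a M\"obius map with $\gamma\tau_1=\tau_2$. The set $\gamma^{-1}W$ is a union of round disks containing $\tau_1$, so $\gamma^{-1}W\subset W$ by ($**$). By symmetry, $\gamma\in\Gamma$.

\medskip
\noindent\textbf{Case 1} ($W=\C$).
Since $z$ has a limit at $i\infty$, its periods are real, so they form an infinite cyclic group. If $\tau\mapsto a\tau+b$ lies in $\Gamma$, multiplication by $a$ preserves that group, so $a=\pm1$. Hence the translations by $N\Z$ have finite index in $\Gamma$. As a meromorphic function of $q^{1/N}\in\C^*$, the function $z$ therefore takes all but finitely many values only finitely often. By Picard's theorem it is rational. So $q\in E$.

\medskip
\noindent\textbf{Case 2} ($W=\HH$).
The group $\Gamma\subset\PSL_2(\R)$ is discrete because $Z$ is nonconstant. The map $Z$ identifies $\Gamma\backslash\HH$ with the complement of a finite set in $\cX$, and all elliptic points lie above $\Sigma$. So $\Gamma$ is a lattice, with a cusp at $\infty$.

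Let $g(\tau)=\ell\tau$. The coordinates of $Z\circ g$ are algebraic over $\C(z)$, so a subgroup $\Gamma_1$ of finite index in $\Gamma$ fixes $Z\circ g$. Then $g\Gamma_1g^{-1}$ is a lattice contained in $\Gamma$, so $g$ commensurates $\Gamma$. The commensurator of $\Gamma$ thus contains all translations by $N\Z[1/\ell]$, and it is not discrete.

By Margulis's criterion, a lattice of infinite index in its commensurator is arithmetic~\cite[Chapter IX]{margulis}. (The criterion is applied to Schwarzian equations in a similar way in~\cite{cfn}.) An arithmetic Fuchsian group with a cusp has a conjugate $h\Gamma h^{-1}$ that is commensurable with $\PSL_2(\Z)$~\cite[Section 8.2]{mr}. As $h(\infty)$ is a rational cusp, we may assume that $h(\tau)=a\tau+b$.

Conjugating $\tau\mapsto\tau+N$ and $g$ by $h$ gives the maps $\tau\mapsto\tau+aN$ and $\tau\mapsto\ell\tau+(1-\ell)b$. Both commensurate $\PSL_2(\Z)$, so both lie in $\mathrm{PGL}_2(\Q)$. Hence $a,b\in\Q$, and $\Gamma$ itself is commensurable with $\PSL_2(\Z)$. Now $z$ and $j$ are both meromorphic on the compactified quotient of $\HH$ by $\Gamma\cap\PSL_2(\Z)$. So $j\in E$, and Proposition~\ref{prop:uniform} is proved.

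\subsection{Proof of Theorem~\ref{thm:main}}

Let $f$ solve Problem M. We may assume that $f\notin k$. Take $z$ from Theorem~\ref{thm:descent}. Since $z\notin k$, Proposition~\ref{prop:uniform} gives $\overline{\C(z)}=\overline{\C(j)}$. Hence $f\in\overline{k(z)}=\overline{\C(q,j)}$.

Conversely, let $f\in\overline{\C(q,j)}$. This field is $\sigma$-stable and has transcendence degree two, so $q$, $f$ and $\sigma f$ satisfy a relation~\eqref{eq:mahler}. All derivatives of $f$ lie in $\overline{k(j,\delta j,\delta^2j)}$, so $f$ is differentially algebraic. \qed

\section{Properties of the Solutions}\label{sec:properties}

The transcendental solutions of Problem M share two properties that can be checked on the equation. When either fails, hypertranscendence reduces to transcendence.

\subsection{Multiplier and degrees}

\begin{corollary}\label{cor:tests}
Let $f\in\cP\setminus k$ satisfy~\eqref{eq:mahler}, with $P$ irreducible in $k[X,Y]$. Then $f$ is hypertranscendental unless both of the following hold:
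\begin{itemize}
\item[(a)] the Puiseux series $-(P_X/P_Y)(q,f,\sigma f)$ has leading coefficient $\ell$;
\item[(b)] $\deg_XP=\deg_YP$.
\end{itemize}
In every case, $q$, $f$, $\delta f$ and $\delta^2f$ are algebraically independent over $\C$.
\end{corollary}

\begin{proof}
Suppose that $f$ is differentially algebraic. Its differential order is three, which gives the last assertion. Differentiating~\eqref{eq:mahler} over $k$ shows that the series in (a) is the series $a$ of~\eqref{eq:a}. So (a) follows from~\eqref{eq:three}.

For (b), note that $K=\overline{k(f)}$ equals $\overline{k(j)}$. For $g,h\in K\setminus k$, put
\[
\nu(g,h)=\frac{[F:k(g)]}{[F:k(h)]},
\]
where $F$ is any finite extension of $k(g,h)$. This is independent of $F$, and $\nu(\sigma g,\sigma h)=\nu(g,h)$. Therefore
\[
\frac{\deg_YP}{\deg_XP}=\nu(f,\sigma f)=\nu(f,j)\,\nu(j,\sigma j)\,\nu(\sigma j,\sigma f)=\nu(j,\sigma j).
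\]
The last number is $1$, because the modular polynomial is symmetric.
\end{proof}

\subsection{An example}

Take $\ell=2$ and consider
\begin{equation}\label{eq:example}
\big(f(q)-f(q^2)-q\big)^2=q^2(1-q)\,f(q)f(q^2).
\end{equation}
This equation depends on $q$ and defines a smooth conic over $k$, of degree two in each unknown. Writing it as $f-\sigma f=q+q\sqrt{(1-q)f\,\sigma f}$ determines recursively a solution
\[
f=1+2q+\tfrac52q^2+\cdots.
\]

\begin{proposition}
This series is hypertranscendental.
\end{proposition}

\begin{proof}
Along $f$ we have $P_X=2q+\cdots$ and $P_Y=-2q+\cdots$. The leading coefficient in Corollary~\ref{cor:tests}(a) is therefore $1$, not $2$. It remains to show that $f\notin k$.

Suppose that $f\in k$, and consider the valuations $v$ of $k/\C$ with $v(q-1)=1$. If $v$ is one of them, so is $v\circ\sigma$. The algebraic function $f$ has only finitely many Puiseux expansions at $q=1$.

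If none of them has a pole, then~\eqref{eq:example} shows that the value of $f$ at $v\circ\sigma$ is its value at $v$ minus $1$. Iterating gives infinitely many values, which is impossible.

Otherwise, let $e>0$ be the largest order of a pole, and suppose that $v(f)=-e$. The right side of~\eqref{eq:example} has valuation greater than $-2e$, so $\sigma f/f$ has the value $1$ at $v$. Hence $f$ also has a pole of order $e$ at $v\circ\sigma$. The absolute value of $(q-1)^ef$ there is $2^e$ times its absolute value at $v$. Iterating gives infinitely many leading coefficients, which is again impossible.
\end{proof}

\end{document}
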